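\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,enumitem}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\interior}{\operatorname{int}}

\begin{document}

\title[Interior of radial projections]{Interior of Radial Projections of Self-Similar Sets from Every Viewpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F\subset\R^d$, $d\geq2$, be a self-similar set with finite rotation group and $\dimH F>d-1$. We prove that the radial projection of $F$ from every point of $\R^d$ has nonempty interior in the sphere. No separation condition is assumed, and the dimension bound is sharp. For missing digit sets this is the geometric conclusion of a conjecture of Yu. We also find an open set of rays, each of which meets $F$ in nearly the expected dimension.

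Two applications give sharp thresholds for point configurations. The side lengths of the triangles in the four-corner Cantor dust of ratio $\lambda$ form a set with nonempty interior if $\lambda>7^{-2/3}$, and a null set if $\lambda<7^{-2/3}$. The middle-third Cantor set contains homothetic copies of a nonempty open set of $k$-point patterns if and only if $k\leq5$.
\end{abstract}

\maketitle

\section{Introduction and main results}

A basic problem in projection theory is to describe the directions in which a fractal set is seen from a given point. Let $d\geq2$ and $z\in\R^d$. The radial projection with viewpoint $z$ is
\[
\Pi_z(x):=\frac{x-z}{|x-z|}\in S^{d-1},\qquad x\neq z.
\]
For $F\subset\R^d$ we write $\Pi_z(F)$ for the image of $F\setminus\{z\}$.

The theory that began with Marstrand~\cite{Marstrand} identifies $d-1$ as the critical dimension. If $\dimH F<d-1$, then $\Pi_z(F)$ is null for every $z$. If $F$ is compact and $\dimH F>d-1$, then $\Pi_z(F)$ has positive measure for almost every $z$. Orponen~\cite{Orponen} showed that the exceptional viewpoints outside $F$ have dimension at most $2(d-1)-\dimH F$.

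These results give no information about a prescribed viewpoint, and none about interior points. For general sets none is available. Removing from a cube thin open cones about a dense sequence of rays from $z$ leaves a compact set of positive volume whose radial projection is nowhere dense.

More is expected under self-similarity. A \emph{self-similar set} is the attractor of finitely many contractions $x\mapsto r_iO_ix+a_i$ with $O_i$ orthogonal. Its \emph{rotation group} is the group generated by the $O_i$. The main examples with trivial rotation group are the \emph{missing digit sets}, generated by the maps $x\mapsto(x+a)/b$ with $a$ in a subset of $\{0,\dots,b-1\}^d$.

Simon and Solomyak~\cite{SimonSolomyak} proved that a purely unrectifiable planar self-similar set of dimension one with the open set condition has null radial projection from every point. Above the critical dimension, Yu~\cite[Conjecture~1.3]{Yu2023} conjectured four regularity properties for the radial projections of a missing digit measure from every point outside its support. He recorded nonempty interior of the projected support as the geometric consequence of the strongest one. He obtained absolute continuity and $L^p$ densities under hypotheses on the Fourier $\ell^1$-dimension, verified for certain digit sets in large bases. Earlier he had conjectured nonempty interior for products of missing digit sets in multiplicatively independent bases~\cite[Conjecture~4.2]{Yu2020}. Miwa~\cite{Miwa} recently disproved that version, and gave a thickness criterion for planar products whose digits form initial blocks.

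We prove the interior statement for all missing digit sets, in every dimension and down to the critical exponent.

\begin{thm}\label{thm:radial}
Let $F\subset\R^d$ be a self-similar set with finite rotation group and $\dimH F>d-1$. Then the following statements hold for every $z\in\R^d$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The interior of $\Pi_z(F)$ in $S^{d-1}$ is nonempty and dense in $\Pi_z(F)$.
\item For every $\eps>0$ there is a nonempty open set of $e\in S^{d-1}$ such that
\[
\dimH\bigl(F\cap\{z+re:r>0\}\bigr)\geq\dimH F-(d-1)-\eps.
\]
\end{enumerate}
\end{thm}

For $0<\lambda<1/2$, let $K_\lambda$ be the attractor of $\{\lambda x,\lambda x+1-\lambda\}$ and let $C_\lambda:=K_\lambda\times K_\lambda$. The set $C_{1/4}\times[0,1]^{d-2}$ has dimension $d-1$, and by~\cite{SimonSolomyak} all its radial projections are null. So the strict inequality in Theorem~\ref{thm:radial} is needed.

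\begin{rem}
The theorem cannot be deduced from regularity of the projected measure. Take base $5$, digits $\{0,1,3,4\}\times\{0,4\}$, and $z=(-1,0)$. The dimension is $\log8/\log5>1$. The natural measure gives mass $2^{-n}$ to the strip $0\leq y\leq5^{-n}$, and this mass is seen from $z$ in an arc of length at most $5^{-n}$. A density of the projected measure would thus have squared $L^2$ norm at least $(5/4)^n$ for every $n$. Hence the parts of Yu's conjecture that assert a square-integrable or more regular density fail, although the geometric conclusion holds.
\end{rem}

Theorem~\ref{thm:radial} is the case $A=\mathrm{Id}$ of a result on maps whose fibers follow a linear vector field.

\begin{thm}\label{thm:general}
Let $F$ be as in Theorem~\ref{thm:radial}, let $U\subset\R^d$ be an open set meeting $F$, and let $f:U\to\R^{d-1}$ be a $C^1$ submersion. Suppose that there are a point $z\notin U$ and an invertible matrix $A$ with
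\[
Df(x)A(x-z)=0\qquad(x\in U).
\]
Then for every $\eps>0$ there is a nonempty open set $V\subset f(F\cap U)$ such that
\[
\dimH\bigl(F\cap f^{-1}(\zeta)\bigr)\geq\dimH F-(d-1)-\eps\qquad(\zeta\in V).
\]
\end{thm}

We apply this to point configurations. McDonald and Taylor~\cite{McDonaldTaylor} proved that the edge lengths of any finite tree in a product of thick Cantor sets form a set with nonempty interior. The first configuration with a cycle is the triangle. Sandberg-Clark and Taylor~\cite{SandbergTaylor} found similar copies of every triangle in $K\times K$ when $K$ has thickness at least one, which for $K_\lambda$ means $\lambda\geq1/3$. Put
\[
T_\lambda:=\bigl\{(|x_1-x_0|,|x_2-x_0|,|x_2-x_1|):x_0,x_1,x_2\in C_\lambda\bigr\}.
\]
For $k\geq3$, let $P_{k,\lambda}$ be the set of $p\in\R^{k-2}$ such that
\[
a+r\{0,p_1,\dots,p_{k-2},1\}\subset K_\lambda\quad\text{for some $a\in\R$ and $r\neq0$.}
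\]

\begin{cor}\label{cor:config}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The set $T_\lambda$ has nonempty interior if $7^{-2/3}<\lambda<1/2$, and is null if $\lambda<7^{-2/3}\approx0.2733$.
\item Let $\lambda\leq1/3$. The set $P_{k,\lambda}$ has nonempty interior if $(2^k-1)\lambda^{k-2}>1$, and is null if $(2^k-1)\lambda^{k-2}<1$. In particular, $P_{k,1/3}$ has nonempty interior if and only if $k\leq5$.
\end{enumerate}
\end{cor}

The proof of Theorem~\ref{thm:general} locates a point of $F$ at which the fiber of $f$ has a favorable direction, and then works in a small cylinder at that point. Localizations of this kind appear in Simon and Taylor~\cite{SimonTaylor} and in Li, Shen and Wu~\cite{LSW}, where the direction is supplied by a thickness or interval-filling condition. Here no explicit direction is available. We show instead that, for a suitable subsystem, the linear projections of the natural measure have continuous densities outside a set of directions of dimension less than $d-1$. A continuous density yields a recurrent compact set in the sense of Moreira and Yoccoz~\cite{MoreiraYoccoz}. Finally, the fiber directions at points of the subsystem form a set of dimension $d-1$, so one of them is favorable.

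The paper is organized as follows. Section~\ref{sec:prelim} sets up the subsystem and the notation. Section~\ref{sec:count} bounds the number of cylinders meeting a tube, and Section~\ref{sec:density} proves continuity of the projected densities. Theorems~\ref{thm:radial} and~\ref{thm:general} are proved in Section~\ref{sec:radial}, and Corollary~\ref{cor:config} in Section~\ref{sec:config}. Section~\ref{sec:open} lists some remaining questions.

\section{Preliminaries}\label{sec:prelim}

Throughout, $m:=d-1$, and $|E|$ is the Lebesgue measure of $E\subset\R^m$. By a \emph{system} $(\lambda,D)$ we mean a strongly separated iterated function system $\{\lambda x+a:a\in D\}$ on $\R^d$ whose dimension
\[
s:=\frac{\log\#D}{\log(1/\lambda)}
\]
exceeds $m$. We call it \emph{split} if $D=D'+D''$ with unique representation, $(\lambda,D')$ is a system, and $D''$ is not contained in an affine hyperplane. The next lemma is a standard reduction; compare~\cite[Proposition~6]{PeresShmerkin}.

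\begin{lem}\label{lem:subsystem}
Let $F$ be as in Theorem~\ref{thm:radial}, let $U$ be an open set meeting $F$, and let $m\leq s_0<\dimH F$. Then $F\cap U$ contains the attractor of a split system of dimension greater than $s_0$.
\end{lem}

\begin{proof}
Replacing $F$ by a small cylinder, we may assume $F\subset U$. Fix $s_0<s_1<s_2<\dimH F$. For small $r$, the set $F$ contains at least $r^{-s_2}$ points with mutual distances greater than $3r$. Choose for each of them a cylinder containing it, with diameter at most $r$ and comparable to $r$. These cylinders are disjoint.

Since the rotation group is finite, the number of linear parts of the corresponding maps is bounded by a power of $\log(1/r)$. Hence, for small $r$, at least $\varrho^{-s_1}$ of the maps share one linear part $\varrho O$. Composing these maps $k$ at a time, where $O^k=\mathrm{Id}$, gives a system $(\lambda_0,D_0)$ of dimension at least $s_1$ with attractor in $F$. As $s_1>m$, the set $D_0$ lies in no hyperplane. For large $l$, the lemma holds with
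\[
\lambda=\lambda_0^l,\qquad D'=D_0+\lambda_0D_0+\dots+\lambda_0^{l-2}D_0,\qquad D''=\lambda_0^{l-1}D_0.\qedhere
\]
\end{proof}

Fix a system and a closed cube $\Omega\subset\R^m$. Constants $C,c>0$ may depend on these data and on the auxiliary functions fixed below, but not on $n$, $\theta$, $\eps$ or $\eta$. The meaning of ``large $n$'' may depend on $\eps$ and $\eta$.

For $w=w_0\cdots w_{n-1}\in D^n$, write
\[
a_w:=\sum_{i<n}\lambda^iw_i=(x_w,y_w)\in\R^m\times\R.
\]
Strong separation gives
\begin{equation}\label{eq:sep}
|a_u-a_v|\geq c\lambda^n\qquad(u,v\in D^n,\ u\neq v).
\end{equation}
Let $\mu$ be the law of $\sum_{i\geq0}\lambda^iw_i$, with independent digits uniform in $D$. For $\theta\in\R^m$, let $\pi_\theta(x,y):=x-y\theta$ be the projection along $(\theta,1)$. Put $\kappa:=\lambda^{s-m}<1$ and define
\[
L_\theta u(t):=\kappa\sum_{a\in D}u\bigl(\lambda^{-1}(t-\pi_\theta a)\bigr).
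\]
This operator preserves integrals, and
\[
L_\theta^nu(t)=\kappa^n\sum_{w\in D^n}u(t_w),\qquad t_w:=\lambda^{-n}(t-\pi_\theta a_w).
\]
For a split system, $L'_\theta$ denotes the operator of $(\lambda,D')$.

Fix a closed ball $B\supset[-1,1]^m$ centered at $0$ such that $\pi_\theta a+\lambda B\subset B$ for all $\theta\in\Omega$ and $a\in D$. In the split case we require this for $a\in D'$ as well. Then the operators preserve the class of functions supported in $B$. The normalized cylinder count is
\[
N_n^\theta:=L_\theta^n\one_B\leq\lambda^{-mn}.
\]
Any larger ball is covered by finitely many translates of $B$. Hence for every $C_0$ there are finitely many vectors $v_i$, independent of $n$, such that
\begin{equation}\label{eq:stable}
N_n^{\theta'}(t')\leq\sum_iN_n^\theta(t+\lambda^nv_i)
\quad\text{if }|\theta-\theta'|,|t-t'|\leq C_0\lambda^n.
\end{equation}

A statement depending on $\theta\in\Omega$ and $n$ holds \emph{typically} if, for some $c'>0$ and all large $n$, it fails only on a set of $\theta$ of outer measure at most $\lambda^{c'n}$. Finitely many typical statements typically hold together. A typical statement also typically holds at all indices $k\in[n/2,2n]$ simultaneously.

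Finally, fix a strictly positive even Schwartz function $\chi$ on $\R^m$ with integral one and with $\widehat\chi$ supported in the unit ball. Put $\chi_r:=r^{-m}\chi(\cdot/r)$.

\section{An upper bound for cylinder counts}\label{sec:count}

In this section we show that $N_n^\theta$ typically grows more slowly than any exponential. The tool is a two-point estimate. A small change of $\theta$ moves the positions $t_w$ and $t_{w'}$ of two distant cylinders relative to each other, so both rarely lie in a given small set. The separate treatment of nearby and distant pairs is of the broad--narrow type used by Bourgain and Guth~\cite{BourgainGuth}.

\begin{lem}\label{lem:twopoint}
Let $\alpha\geq0$, let $\eps>0$ be small, let $n$ be large, and put $\delta=\lambda^n$. Let $0<r\leq1$, and let $Q\subset\Omega$ be a cube with side in $[r\delta^{1+\eps},r\delta]$. Suppose that some $\theta_0\in Q$ satisfies
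\[
\|N_k^{\theta_0}\|_\infty\leq\delta^{-\alpha-\eps}\qquad(n/2\leq k\leq n).
\]
Let $X,Y\subset B$ be Borel sets, and let $Y^+$ be the $\delta$-neighborhood of $Y$. Then, for all $\theta\in Q$ outside a set of measure $\delta^\eps|Q|$,
\[
\bigl|\{t\in Y:L_\theta^n\one_X(t)\geq\delta^{-\alpha+\eps}\}\bigr|
\leq\delta^{-C\eps}\,|Y^+|\,\|\one_X*\chi_r\|_2^2.
\]
\end{lem}

\begin{proof}
Denote the set on the left by $Z(\theta)$, and put $j=\lceil3\eps n/(s-m)\rceil\leq n/2$. By \eqref{eq:stable}, the hypothesis holds at every $\theta\in Q$ with an extra factor $C$.

Fix $\theta\in Q$, $t\in\R^m$ and $y\in\R$. If $t_w\in B$ and $|y_w-y|\leq\lambda^j$, then $a_w$ is within $C\lambda^j$ of $(t+y\theta,y)$. By \eqref{eq:sep}, there are at most $C$ choices for the prefix of $w$ of length $j$. Therefore
\[
\kappa^n\#\{w:t_w\in B,\ |y_w-y|\leq\lambda^j\}
\leq C\kappa^j\|N_{n-j}^\theta\|_\infty
\leq\tfrac12\delta^{-\alpha+\eps}.
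\]
It follows that, for $t\in Z(\theta)$,
\begin{equation}\label{eq:broad}
\kappa^{2n}\sum_{|y_w-y_{w'}|>\lambda^j}\one_X(t_w)\one_X(t_{w'})\geq\tfrac12\delta^{-2\alpha+2\eps}.
\end{equation}

Let $\mathcal P$ be the set of pairs $(w,w')$ that contribute to this sum for some $\theta\in Q$ and some $t\in Y$. For such a pair, $\pi_{\theta_0}a_w$ and $\pi_{\theta_0}a_{w'}$ are within $C\delta$ of the same point of $Y$. Since $Y$ is covered by $C\delta^{-m}|Y^+|$ balls of radius $\delta$,
\begin{equation}\label{eq:pairs}
\kappa^{2n}\#\mathcal P\leq C\delta^{-m}|Y^+|\,\delta^{-2\alpha-2\eps}.
\end{equation}

Put $\Phi(v):=\int\one_X(u)\one_X(u+v)\,du$. For $(w,w')\in\mathcal P$,
\[
\int\one_X(t_w)\one_X(t_{w'})\,dt=\delta^m\Phi\bigl(\delta^{-1}\pi_\theta(a_w-a_{w'})\bigr).
\]
If $\theta$ is uniform in $Q$, the argument of $\Phi$ is uniform in a cube with side in $[r\delta^\eps\lambda^j,Cr]$. Let $v_0$ be the center of this cube. The density of the argument is at most $C(\delta^\eps\lambda^j)^{-m}(\chi_r*\chi_r)(\cdot-v_0)$. By the Cauchy--Schwarz inequality,
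\[
\int\Phi(v)(\chi_r*\chi_r)(v-v_0)\,dv\leq\|\one_X*\chi_r\|_2^2.
\]
Now integrate \eqref{eq:broad} over $t\in Z(\theta)$, average over $Q$, and use \eqref{eq:pairs}. This gives
\[
\frac1{|Q|}\int_Q|Z(\theta)|\,d\theta
\leq C\delta^{-4\eps}(\delta^\eps\lambda^j)^{-m}|Y^+|\,\|\one_X*\chi_r\|_2^2.
\]
Markov's inequality completes the proof.
\end{proof}

We always use Lemma~\ref{lem:twopoint} in the following way. We partition $\Omega$ into congruent cubes and choose in each cube, when possible, a point $\theta_0$ with some typical properties. The cubes containing no such point have exponentially small total measure. The sets $X$ and $Y$ are then chosen separately for each remaining cube, and the conclusion holds typically.

\begin{prop}\label{prop:flat}
For every $\eta>0$, typically $\|N_n^\theta\|_\infty\leq\lambda^{-\eta n}$.
\end{prop}

\begin{proof}
Let $\alpha\leq m$ be the infimum of the numbers $\eta>0$ with this property, and suppose that $\alpha>0$. Put
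\[
E_n(\theta,\eps):=\{t:N_n^\theta(t)\geq\lambda^{(-\alpha+\eps)n}\}.
\]
By \eqref{eq:stable}, for large $n$,
\begin{equation}\label{eq:Eplus}
\Bigl|\Bigl(\bigcup_{|\theta'-\theta|\leq\sqrt m\lambda^n}E_n(\theta',\eps)\Bigr)^+\Bigr|\leq C|E_n(\theta,2\eps)|,
\end{equation}
where $+$ denotes the $\lambda^n$-neighborhood. Call $\beta>0$ \emph{admissible} if typically $|E_n(\theta,\eps)|\leq\lambda^{\beta n}$ for some $\eps>0$, and hence for all smaller $\eps$. Since $\int N_n^\theta=|B|$, the number $\alpha/2$ is admissible.

We claim that $4\beta/3$ is admissible whenever $\beta$ is. Take $\eps$ small and put $\delta=\lambda^n$. Consider a cube $Q$ with side in $[\delta/2,\delta]$ that contains a point $\theta_0$ with
\[
|E_n(\theta_0,8\eps)|\leq\delta^\beta,\qquad
\|N_k^{\theta_0}\|_\infty\leq\delta^{-\alpha-\eps}\quad(n/2\leq k\leq n).
\]
The compact set $X:=\bigcup_{\theta\in Q}E_n(\theta,4\eps)$ satisfies $|X^+|\leq C\delta^\beta$ by \eqref{eq:Eplus}. For $\theta\in Q$ we have $\|N_n^\theta\|_\infty\leq C\delta^{-\alpha-\eps}$, so
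\[
N_n^\theta\leq\delta^{-\alpha+4\eps}\one_B+C\delta^{-\alpha-\eps}\one_X.
\]
Apply $L_\theta^n$ and evaluate at a point $t\in E_{2n}(\theta,\eps)$. We obtain
\[
\delta^{-2\alpha+2\eps}\leq C\delta^{-2\alpha+3\eps}+C\delta^{-\alpha-\eps}L_\theta^n\one_X(t).
\]
Thus $L_\theta^n\one_X(t)\geq\delta^{-\alpha+4\eps}$. Since $N_n^\theta\geq L_\theta^n\one_X$, this also shows that $t\in X$.

Apply Lemma~\ref{lem:twopoint} with $Y=X$, $r=1$, and $4\eps$ in place of $\eps$. As $\|\one_X*\chi\|_2\leq C|X|$, typically
\[
|E_{2n}(\theta,\eps)|\leq\delta^{3\beta-C\eps}.
\]
For large $n$, the set $E_{2n+1}(\theta,\eps/2)$ is covered by $\#D$ contracted copies of $E_{2n}(\theta,\eps)$. The claim follows once $C\eps<\beta/3$.

Consequently some $\beta>m$ is admissible, with a corresponding $\eps<\alpha$. If $E_n(\theta,\eps/2)$ is nonempty, then $|E_n(\theta,\eps)|\geq c\lambda^{mn}$ by \eqref{eq:Eplus}. So $E_n(\theta,\eps/2)$ is typically empty, which contradicts the definition of $\alpha$.
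\end{proof}

\section{Continuous densities of linear projections}\label{sec:density}

In this section the system is split, and we prove the following statement. Yu~\cite{Yu2023} obtained continuous densities in almost every direction for measures of Fourier $\ell^1$-dimension greater than $m$; we need no such hypothesis.

\begin{prop}\label{prop:density}
There is a set $\mathcal E\subset\Omega$ with $\dimH\mathcal E<m$ such that $\pi_\theta\mu$ has a continuous density for every $\theta\in\Omega\setminus\mathcal E$.
\end{prop}

Fix a smooth function $\varphi$ supported in $B$ with integral one, and set
\[
\psi_\theta:=L_\theta\varphi-\varphi,\qquad g_n^\theta:=L_\theta^n\psi_\theta.
\]
The functions $L_\theta^n\varphi=\varphi+\sum_{k<n}g_k^\theta$ converge weakly to $\pi_\theta\mu$. It therefore suffices to sum the norms $\|g_n^\theta\|_\infty$. Termwise differentiation gives, for $\theta\in\Omega$,
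\begin{equation}\label{eq:deriv}
|g_n^\theta|\leq CN_n^\theta,\qquad
|\nabla_tg_n^\theta|+|\nabla_\theta g_n^\theta|\leq C\lambda^{-n}N_n^\theta.
\end{equation}

\subsection{Two auxiliary estimates}

The first estimate is a quantitative form of the $L^2$ projection theorem.

\begin{lem}\label{lem:L2}
We have $\int_\Omega\|g_n^\theta\|_2^2\,d\theta\leq C\lambda^{(s-m)n/2}$.
\end{lem}

\begin{proof}
Put $\delta=\lambda^n$ and $\Psi_\theta(v):=\int\psi_\theta(u)\psi_\theta(u+v)\,du$. Then $\int\Psi_\theta=0$ for every $\theta$. Fix a smooth compactly supported function $h\geq\one_\Omega$. The function $h(\theta)\Psi_\theta(v)$ is smooth and compactly supported in $(\theta,v)$. For $p=(x,y)$, let
\[
I(p):=\int h(\theta)\Psi_\theta\bigl(\delta^{-1}(x-y\theta)\bigr)\,d\theta.
\]
This is bounded, and it vanishes unless $|x|\leq C(|y|+\delta)$.

If $|y|\geq\delta$, substitute $\theta=x/y-\delta v/y$. The Jacobian is $(\delta/|y|)^m$. Replacing $\theta$ by $x/y$ in $h(\theta)\Psi_\theta(v)$ makes an error $O(\delta/|y|)$ and leaves a function of $v$ with integral zero. Hence
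\[
|I(p)|\leq C\min\{1,\delta/|p|\}^{m+1}.
\]
By \eqref{eq:sep}, for fixed $w$ and $j\leq n$, the proportion of words $w'\in D^n$ with $|a_w-a_{w'}|\leq\lambda^j$ is at most $C\lambda^{js}$. Since $s\leq m+1$,
\begin{align*}
\int h(\theta)\|g_n^\theta\|_2^2\,d\theta
&=\delta^{-m}(\#D)^{-2n}\sum_{w,w'}I(a_w-a_{w'})\\
&\leq C\delta^{-m}\sum_{j=0}^n\lambda^{js}\lambda^{(n-j)(m+1)}
\leq C(n+1)\delta^{s-m}.\qedhere
\end{align*}
\end{proof}

Let $\sigma_{\theta,n}$ be the law of $\pi_\theta a_w$ for $w$ uniform in $(D'')^n$. Then
\begin{equation}\label{eq:split}
L_\theta^nu=\sigma_{\theta,n}*(L'_\theta)^nu.
\end{equation}
Splitting off a sparse set of digits to gain Fourier decay is a device of Shmerkin~\cite{Shmerkin2014}. The second estimate comes from the Erd\H{o}s--Kahane counting argument~\cite{Kahane}, in the form used by Kaufman~\cite{Kaufman}.

\begin{lem}\label{lem:EK}
For every $b>0$ there is $\gamma>0$ such that, for all $\theta\in\Omega$ and all large $n$,
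\[
\bigl|\{\xi:|\xi|\leq\lambda^{-n},\ |\widehat\sigma_{\theta,n}(\xi)|\geq\lambda^{\gamma n}\}\bigr|\leq\lambda^{-bn}.
\]
\end{lem}

\begin{proof}
The differences of elements of $D''$ span $\R^d$. By compactness, for each $\theta\in\Omega$ we can choose $v_1,\dots,v_m\in\pi_\theta(D''-D'')$ with $|\det(v_1,\dots,v_m)|\geq c$.

Fix $i$ and a frequency $\xi$ in the set above. For $j<n$, let $k_j$ be a nearest integer to $\lambda^j\xi\cdot v_i$. Call $j$ \emph{bad} if $|\lambda^j\xi\cdot v_i-k_j|\geq\lambda/4$. The transform $\widehat\sigma_{\theta,n}(\xi)$ is a product of $n$ factors of modulus at most one, and each bad index gives a factor of modulus at most $1-c$. So there are at most $C\gamma n$ bad indices.

There are at most $C$ choices for $k_{n-1}$, and at most $C$ choices for $k_j$ given $k_{j+1}$. If neither $j$ nor $j+1$ is bad, then $|k_j-k_{j+1}/\lambda|<1/2$, so $k_j$ is determined by $k_{j+1}$. The number of possible values of $k_0$ is thus at most
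\[
C\sum_{l\leq C\gamma n}\binom nlC^{l}\leq\lambda^{-bn/(2m)},
\]
provided $\gamma$ is small and $n$ is large. Hence $(\xi\cdot v_1,\dots,\xi\cdot v_m)$ lies in a set of measure at most $\lambda^{-bn/2}$. The determinant bound gives the lemma.
\end{proof}

\subsection{Uniform decay of the increments}

Suppose that $g_n^\theta$ is large only on a set of measure $P$. Two applications of Lemma~\ref{lem:twopoint} lead to the bound $P^3$ at level $3n$, which is no improvement of the exponent. Lemma~\ref{lem:EK}, used between the two applications, supplies a strict gain. Iterating this gain makes the set empty.

\begin{prop}\label{prop:sup}
There is $\eps\in(0,1/2)$ such that typically $\|g_n^\theta\|_\infty\leq2\lambda^{\eps n}$.
\end{prop}

\begin{proof}
Put $H_n(\theta,\eps):=\{t:|g_n^\theta(t)|>\lambda^{\eps n}\}$. Say that $\beta$ is \emph{attained} if typically $|H_n(\theta,\eps)|\leq\lambda^{\beta n}$ for some $\eps>0$, and hence for all smaller $\eps$. By Lemma~\ref{lem:L2} and Markov's inequality, $\beta_0:=(s-m)/4$ is attained. Choose $\gamma\leq\beta_0/4$ as in Lemma~\ref{lem:EK} with $b=\beta_0/2$. We show that if $\beta\geq\beta_0$ is attained, then so is $\beta+\gamma/2$.

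Let $\eta>0$ be small and put $\delta=\lambda^n$. For a function $u$, write
\[
[u]_l:=\{t:|u(t)|>\delta^{l\eta}\}.
\]
Set $G^\theta:=(L'_\theta)^ng_n^\theta$. By \eqref{eq:split},
\[
g_{2n}^\theta=\sigma_{\theta,n}*G^\theta,\qquad g_{3n}^\theta=L_\theta^ng_{2n}^\theta.
\]
Apply Proposition~\ref{prop:flat} to both $D$ and $D'$, with exponent $\eta/10$. Together with \eqref{eq:stable} and \eqref{eq:deriv}, it shows that the following properties hold typically.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The functions $g_n^\theta$, $G^\theta$, $g_{2n}^\theta$, and the cylinder counts of both systems at levels in $[n/2,2n]$, are bounded in modulus by $\delta^{-\eta}$.
\item If $k\in\{n,2n\}$, $\theta'\in\Omega$ and $|\theta'-\theta|\leq\sqrt m\lambda^k$, then
\[
\|g_k^{\theta'}-g_k^\theta\|_\infty\leq\delta^{-\eta}\lambda^{-k}|\theta'-\theta|.
\]
\end{enumerate}
Since $\beta$ is attained and $\eta$ is small, typically also
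\begin{enumerate}[label=\textup{(\alph*)},resume]
\item $|[g_n^\theta]_9|\leq\delta^\beta$.
\end{enumerate}

Let $\theta$ satisfy (a), and let $T$ be $L_\theta^n$, $(L'_\theta)^n$, or convolution with $\sigma_{\theta,n}$. If $|u|\leq\delta^{-\eta}\one_B$, then
\[
|Tu|\leq\delta^{(l+1)\eta}+\delta^{-\eta}T\one_{[u]_{l+2}}.
\]
For large $n$ this gives
\begin{equation}\label{eq:descend}
[Tu]_l\subset\{T\one_{[u]_{l+2}}\geq\delta^{(l+2)\eta}\}.
\end{equation}

\smallskip
\emph{Step 1: the digits in $D'$.} Consider a cube $Q$ with side in $[\frac12\delta^{1+11\eta},\delta^{1+11\eta}]$ that contains a point $\theta_0$ satisfying (a)--(c). Put $X=[g_n^{\theta_0}]_9$. By (b), we have $[g_n^\theta]_8\subset X$ for every $\theta\in Q$. If $\theta\in Q$ satisfies (a), then \eqref{eq:descend} gives
\begin{equation}\label{eq:G6}
[G^\theta]_6\subset\{(L'_\theta)^n\one_X\geq\delta^{8\eta}\}.
\end{equation}
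Apply Lemma~\ref{lem:twopoint} to $D'$ with $\alpha=0$, $\eps=12\eta$, $r=1$ and $Y=B$. It follows that typically $|[G^\theta]_6|\leq\delta^{2\beta-C\eta}$.

Let $p:=\one_{[G^\theta]_6}*\chi_\delta$. We have
\[
\one_X*\chi\leq C|X|\sum_{k\in\Z^m}(1+|k|)^{-m-1}\one_{B+k},
\]
and each $(L'_\theta)^n\one_{B+k}$ is a translate of the cylinder count of $D'$. So \eqref{eq:G6} and (a) give
\[
p\leq\delta^{-8\eta}(L'_\theta)^n(\one_X*\chi)\leq\delta^{\beta-C\eta}.
\]
Therefore, typically,
\[
\|p\|_1\leq\delta^{2\beta-C\eta},\qquad\|p\|_2^2\leq\delta^{3\beta-C\eta}.
\]

\smallskip
\emph{Step 2: the digits in $D''$.} By \eqref{eq:descend},
\[
\one_{[g_{2n}^\theta]_4}\leq\delta^{-6\eta}\sigma_{\theta,n}*\one_{[G^\theta]_6}.
\]
The transform $\widehat p$ is supported in $\{|\xi|\leq\delta^{-1}\}$. Plancherel's theorem and Lemma~\ref{lem:EK} show that, typically,
\begin{equation}\label{eq:gain}
\begin{aligned}
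\|\one_{[g_{2n}^\theta]_4}*\chi_\delta\|_2^2
&\leq\delta^{-12\eta}\bigl(\delta^{2\gamma}\|p\|_2^2+\delta^{-\beta_0/2}\|p\|_1^2\bigr)\\
&\leq\delta^{3\beta+2\gamma-C\eta}.
\end{aligned}
\end{equation}
In the last step we used $\beta-\beta_0/2\geq2\gamma$.

\smallskip
\emph{Step 3: a finer partition of directions.} Consider a cube $Q$ with side in $[\frac12\delta^{2+6\eta},\delta^{2+6\eta}]$ that contains a point $\theta_0$ satisfying (a), (b) and \eqref{eq:gain}. Now put $X=[g_{2n}^{\theta_0}]_4$. By (b), we have $[g_{2n}^\theta]_3\subset X$ for every $\theta\in Q$. If $\theta\in Q$ satisfies (a), then \eqref{eq:descend} gives
\[
H_{3n}(\theta,\eta/3)=[g_{3n}^\theta]_1\subset\{L_\theta^n\one_X\geq\delta^{3\eta}\}.
\]
Apply Lemma~\ref{lem:twopoint} with $\alpha=0$, $\eps=7\eta$, $r=\delta$ and $Y=B$. We obtain, typically,
\[
|H_{3n}(\theta,\eta/3)|\leq\delta^{3\beta+2\gamma-C\eta}.
\]
For $i=1,2$ and large $n$, the set $H_{3n+i}(\theta,\eta/4)$ is covered by $(\#D)^i$ contracted copies of $H_{3n}(\theta,\eta/3)$. Taking $C\eta<\gamma/4$ shows that $\beta+\gamma/2$ is attained.

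\smallskip
Since $\gamma$ does not depend on $\beta$, the number $3m$ is attained, with some $\eps<1/2$. By \eqref{eq:deriv} and Proposition~\ref{prop:flat}, typically $|\nabla_tg_n^\theta|\leq\lambda^{-(1+\eps)n}$. If $\|g_n^\theta\|_\infty>2\lambda^{\eps n}$ for such a $\theta$, then $H_n(\theta,\eps)$ contains a ball of radius $\lambda^{2n}$. For large $n$ this is incompatible with $|H_n(\theta,\eps)|\leq\lambda^{3mn}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
Take $\eps$ from Proposition~\ref{prop:sup}, and take $c'\in(0,1)$ such that its conclusion fails only on a set of measure at most $\lambda^{c'n}$. Put
\[
\mathcal E_n:=\{\theta\in\Omega:\|g_n^\theta\|_\infty>3\lambda^{\eps n}\}.
\]
By \eqref{eq:deriv}, $|\nabla_\theta g_n^\theta|\leq C\lambda^{-(m+1)n}$. So, for large $n$, the conclusion of Proposition~\ref{prop:sup} fails at every point of $\Omega$ within $\lambda^{(m+2)n}$ of $\mathcal E_n$. Hence $\mathcal E_n$ is covered by $C\lambda^{c'n-m(m+2)n}$ balls of radius $\lambda^{(m+2)n}$. The set $\mathcal E:=\limsup_n\mathcal E_n$ therefore has dimension at most $m-c'/(m+2)$. For $\theta\notin\mathcal E$, the series $\varphi+\sum_ng_n^\theta$ converges uniformly, and its sum is the density of $\pi_\theta\mu$.
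\end{proof}

\section{Interior of radial projections}\label{sec:radial}

In this section we prove Theorems~\ref{thm:radial} and~\ref{thm:general}. Let $F_0$ denote the attractor of a system $(\lambda,D)$. We first show that one favorable fiber direction suffices.

\begin{lem}\label{lem:filling}
Let $\theta\in\Omega$, and suppose that $\pi_\theta\mu$ has a continuous density. Let $f$ be a $C^1$ map from a neighborhood of $x_0\in F_0$ to $\R^m$ with $\ker Df(x_0)=\R(\theta,1)$. Then for every $\eps>0$ there is a nonempty open set $V\subset\R^m$ such that, for every $\zeta\in V$, the set $F_0\cap f^{-1}(\zeta)$ is nonempty and has dimension at least $s-m-\eps$.
\end{lem}

\begin{proof}
After composing $f$ with an invertible linear map, we may assume that $Df(x_0)=\pi_\theta$. The density $\rho$ is supported in $B$ and satisfies $L_\theta\rho=\rho$. If $t_w\in B$, then $\pi_\theta$ maps the cylinder $a_w+\lambda^nF_0$ into $t+2\lambda^nB$. Consequently
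\[
N_n^\theta(t)\leq|2B|\sup_{t+2\lambda^nB}\rho.
\]
Choose $0<h<\max\rho$ with $8h|2B|\leq1$. The set $R:=\{\rho\geq h\}$ is compact and has nonempty interior. By uniform continuity of $\rho$, for large $n$ we have $N_n^\theta(t)\leq2|2B|\rho(t)$ for all $t\in R$.

Let $t\in R$. In the identity $\rho(t)=\kappa^n\sum_w\rho(t_w)$, the terms with $\rho(t_w)<2h$ contribute at most $2hN_n^\theta(t)\leq\rho(t)/2$. So at least
\[
M:=\Bigl\lceil\frac{h\kappa^{-n}}{2\|\rho\|_\infty}\Bigr\rceil
\]
words $w\in D^n$ satisfy $\rho(t_w)\geq2h$. Fix $n$ so large that also $M\geq\lambda^{-n(s-m-\eps)}$.

Choose $r>0$ such that $R$ contains the closed $r$-neighborhood of $\{\rho\geq2h\}$. Choose a closed ball $W$ about $x_0$ on which
\[
\|Df-\pi_\theta\|\max_{w\in D^n}|a_w|\leq r\lambda^n.
\]
Let $u$ be a prefix of the coding of $x_0$, so long that $a_v\in W$ for every word $v$ beginning with $u$. Write $|u|$ for its length, and set
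\[
V:=f(a_u)+\lambda^{|u|}\interior R.
\]

Fix $\zeta\in V$. For a word $v$ beginning with $u$, put $\tau(v):=\lambda^{-|v|}(\zeta-f(a_v))$. Then $\tau(u)\in R$. Since $a_{vw}=a_v+\lambda^{|v|}a_w$, the mean value inequality gives
\[
\bigl|\tau(vw)-\lambda^{-n}(\tau(v)-\pi_\theta a_w)\bigr|\leq r\qquad(w\in D^n).
\]
Thus, whenever $\tau(v)\in R$, at least $M$ words $w\in D^n$ satisfy $\tau(vw)\in R$. We obtain an infinite $M$-ary tree of words rooted at $u$. As $R$ is bounded, every branch converges to a point of $F_0\cap f^{-1}(\zeta)$. By strong separation and the mass distribution principle, these points form a set of dimension at least $\log M/\log\lambda^{-n}\geq s-m-\eps$.
\end{proof}

To find a favorable direction we use a classical bound for exceptional projections. For $e\in S^m$, let $P_e$ be the orthogonal projection onto $e^\perp$.

\begin{thm}[{\cite{Falconer1982,PeresSchlag}; see \cite[Theorem~3.1(ii)]{FFJ}}]\label{thm:exceptional}
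Let $E\subset\R^{m+1}$ be a Borel set with $s=\dimH E>m$, and let $s-m<t<m$. Then
\[
\dimH\{e\in S^m:\dimH P_e(E)<t\}\leq m-(s-t).
\]
\end{thm}

The first part of the next proof is an elementary case of the semicontinuity principle of Hochman and Shmerkin~\cite{HochmanShmerkin}.

\begin{lem}\label{lem:fulldim}
If $z\notin F_0$, then $\dimH\Pi_z(F_0)=m$.
\end{lem}

\begin{proof}
Put $\beta=\dimH\Pi_z(F_0)$. Polar coordinates about $z$ show that $\beta\geq s-1\geq s-m$. We claim that
\begin{equation}\label{eq:semi}
\dimH P_e(F_0)\leq\beta\qquad(e\in\Pi_z(F_0)).
\end{equation}
Let $e=\Pi_z(x_0)$ with $x_0\in F_0$, and let $0<t<\dimH P_e(F_0)$. For large $n$ there are at least $\lambda^{-nt}$ words $w\in D^n$ for which the sets $P_e(a_w+\lambda^nF_0)$ are pairwise disjoint. The corresponding maps generate a self-similar set $F_1\subset F_0$ with $\dimH F_1\geq t$.

By self-similarity there is $c_1>0$ such that $|P_e(x-x')|\geq c_1|x-x'|$ on $F_1$. The same bound holds on every copy $a_u+\lambda^{|u|}F_1\subset F_0$. Since $D\Pi_z(x_0)=|x_0-z|^{-1}P_e$, the map $\Pi_z$ is bi-Lipschitz on any such copy that is close enough to $x_0$. Hence $\beta\geq t$, which proves \eqref{eq:semi}.

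Suppose that $\beta<m$, and choose $t$ with $\beta<t<\min\{m,\beta+s-m\}$. By \eqref{eq:semi} and Theorem~\ref{thm:exceptional}, we get $\beta\leq m-(s-t)<\beta$. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The vector $A(x-z)$ is nonzero on $U$. Shrink $U$ to a small ball meeting $F$ and permute the coordinates. We may then assume that $A(x-z)$ is a nonzero multiple of $(\Theta(x),1)$ for $x\in U$, where $\Theta$ takes values in a cube $\Omega$. Since $f$ is a submersion,
\[
\ker Df(x)=\R(\Theta(x),1)\qquad(x\in U).
\]
By Lemma~\ref{lem:subsystem}, the set $F\cap U$ contains the attractor $F_0$ of a split system with $s>\dimH F-\eps/2$.

The map $\Theta$ is the composition of $\Pi_z$ with a local diffeomorphism from an open subset of $S^m$ to $\R^m$. So $\dimH\Theta(F_0)=m$ by Lemma~\ref{lem:fulldim}. By Proposition~\ref{prop:density}, there is $x_0\in F_0$ such that $\pi_{\Theta(x_0)}\mu$ has a continuous density. Lemma~\ref{lem:filling}, with $\eps/2$ in place of $\eps$, completes the proof.
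\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radial}]
Let $x\in F\setminus\{z\}$, and let $U$ be a small ball about $x$. Let $f$ be $\Pi_z$ followed by a chart of the sphere. Theorem~\ref{thm:general} applies with $A=\mathrm{Id}$ and gives (ii). It also shows that $\Pi_z(F\cap U)$ has interior points. Shrinking $U$ gives interior points arbitrarily close to $\Pi_z(x)$, which proves (i).
\end{proof}

\section{Triangles and patterns in Cantor sets}\label{sec:config}

We now prove Corollary~\ref{cor:config}. Taking differences removes the translations and leaves a self-similar set. For $k\geq3$, put
\[
\Delta_k:=\{(x_1-x_0,\dots,x_{k-1}-x_0):x_0,\dots,x_{k-1}\in K_\lambda\}\subset\R^{k-1}.
\]
This is the attractor of the $2^k-1$ maps
\[
u\mapsto\lambda u+(1-\lambda)a,\qquad a\in\{0,1\}^{k-1}\cup\{0,-1\}^{k-1}.
\]
If $\lambda\leq1/3$, the open set condition holds with the cube $(-1,1)^{k-1}$. Hence
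\begin{equation}\label{eq:Delta}
\dimH\Delta_k=\frac{\log(2^k-1)}{\log(1/\lambda)}\qquad(\lambda\leq1/3),
\end{equation}
and likewise $\dimH(\Delta_3\times\Delta_3)=2\dimH\Delta_3$ in this range.

\begin{proof}[Proof of Corollary~\ref{cor:config}]
(i) Let
\[
F:=\{(x_1-x_0,x_2-x_0):x_0,x_1,x_2\in C_\lambda\}\subset\R^2\times\R^2.
\]
Up to a permutation of coordinates, $F=\Delta_3\times\Delta_3$. It is self-similar with trivial rotation group. Moreover $T_\lambda=f(F)$ for the Lipschitz map
\[
f(u,v)=(|u|,|v|,|u-v|).
\]
If $\lambda<7^{-2/3}$, then $\dimH F<3$ by \eqref{eq:Delta}, so $T_\lambda$ is null.

If $7^{-2/3}<\lambda\leq1/3$, then $\dimH F>3$ by \eqref{eq:Delta}. If $\lambda>1/3$, then $K_\lambda-K_\lambda=[-1,1]$, so the vertical section of $\Delta_3$ over each point of $[-1,1]$ contains a translate of $K_\lambda$. The slicing and product inequalities~\cite[Chapter~7]{FalconerBook} then give
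\[
\dimH F\geq2(1+\dimH K_\lambda)>3.
\]
Let $U$ be the set of linearly independent pairs $(u,v)$. It is open, meets $F$, and does not contain $0$. On $U$ the map $f$ is a smooth submersion, and it is invariant under simultaneous rotation of $u$ and $v$. Thus Theorem~\ref{thm:general} applies with $z=0$ and $A(u,v)=(Ju,Jv)$, where $J$ is the rotation by a right angle.

(ii) The set $P_{k,\lambda}$ is the image of $\Delta_k\cap\{u_{k-1}\neq0\}$ under the submersion
\[
u\mapsto(u_1/u_{k-1},\dots,u_{k-2}/u_{k-1}).
\]
It is null if $\dimH\Delta_k<k-2$. It has nonempty interior if $\dimH\Delta_k>k-2$, by Theorem~\ref{thm:general} with $z=0$ and $A=\mathrm{Id}$. Now use \eqref{eq:Delta}. For the last assertion, note that $2^k-1>3^{k-2}$ for $k=3,4,5$, while $2^k-1<3^{k-2}$ for $k\geq6$.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:open}

Theorem~\ref{thm:radial} gives the sharp dimension threshold for interior points of radial projections when the rotation group is finite. The following questions are not answered here.
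\begin{enumerate}[label=\textup{(\arabic*)}]
\item Does Theorem~\ref{thm:radial} hold when the rotation group is infinite? Lemma~\ref{lem:filling} uses that all cylinders are viewed in the same direction after rescaling. Miwa's example~\cite{Miwa} shows that the conclusion can fail for products in independent bases, where the rescaled direction varies.
\item Does $T_\lambda$ have empty interior at $\lambda=7^{-2/3}$? At this parameter the set $\Delta_3\times\Delta_3$ has dimension exactly $3$, so neither part of our argument applies.
\item The proof does not locate the open sets it produces. It would be interesting to exhibit an explicit open set of five-point patterns that all occur in the middle-third Cantor set.
\end{enumerate}

\end{document}
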